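\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\def\Proof{\noindent{\it Proof -- }}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\En{{\mathcal E}}
\def\R{{\mathcal R}}
\def\Var{\operatorname{Var}}
\def\Cat{\operatorname{Cat}}
\def\Tam{\operatorname{Tam}}
\def\Dis{\operatorname{Dis}}
\def\trel{t_{\rm rel}}

\begin{document}
\title{Random rotations in the $m$-Tamari lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tamari lattice orders bracketings by the associativity rule. Its cover
graph is the graph of flips between triangulations of a convex polygon. Aldous
conjectured that the random walk on this graph has a relaxation time of order
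$n^{3/2}$, and Molloy, Reed and Steiger proved a lower bound of that order.

We show that the conjecture fails by a power of $n$: the relaxation time and
the mixing time are at least $c\,n^{1+1/\sqrt2}$, where
$1+1/\sqrt2=1.707\dots$ The same bound holds in the $m$-Tamari lattice for
every $m$. The slow function that proves it is the probability that the set of
ancestors of a node meets an independent random fractal. We then extend the
bound to flips of dissections into $(m+2)$-gons.
\end{abstract}

\maketitle
\footnotesize
\tableofcontents
\normalsize

\section{Introduction}

The rotation of binary trees, that is, the rule $(xy)z\to x(yz)$, generates the
Tamari order. This order governs the product of the Loday-Ronco
algebra~\cite{LR}, the free dendriform algebra on one generator. Bergeron and
Pr\'eville-Ratelle~\cite{BPR} placed it in an infinite family, the $m$-Tamari
lattices, whose elements are counted by the Fuss-Catalan numbers.
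Novelli~\cite{Nov}, and then L\'opez, Pr\'eville-Ratelle and Ronco~\cite{LPR},
constructed the corresponding analogues of dendriform algebras.

These algebras describe how the lattices are built from smaller ones. They
leave aside the quantitative questions about the rotations themselves, of which
two are classical for $m=1$. The first asks how many rotations are needed to
connect two trees, and was settled by Sleator, Tarjan and Thurston~\cite{STT}
and Pournin~\cite{Pou}. The second asks how many \emph{random} rotations are
needed to forget the initial tree. It was raised by Aldous~\cite{Ald,AldOP} in
the language of triangulations, and he conjectured that the relaxation time for
trees with $n$ nodes is of order $n^{3/2}$.

Molloy, Reed and Steiger~\cite{MRS} proved a lower bound of order $n^{3/2}$,
which to our knowledge has not been improved. Later work has concerned upper
bounds. The mixing time is $O(n^5\log n)$ by McShine and Tetali~\cite{MT} and
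$O(n^3\log^3n)$ by Eppstein and Frishberg~\cite{EF}. A bound $n^2$, up to
logarithmic factors, has been announced by Alev, Frishberg, Sarantis and
Tetali~\cite{AFST}.

\medskip
We shall disprove the conjecture. For every $m\geq1$, the random walk on the
cover graph of the $m$-Tamari lattice of size $n$ satisfies
\begin{equation}
\label{main}
\trel\ \geq\ c_m\, n^{1+1/\sqrt2},
\end{equation}
with $c_m>0$ (Theorem~\ref{th-tam}). We do not determine the true exponent.

The exponent $3/2$ is what one gets by observing the depth of a node, that is,
by counting its ancestors. Their positions form a set of dimension $1/2$, and a
rotation adds or removes at most one of them. We measure this set in another
way, by the probability that it meets an independent random set of dimension
$3/4$. This quantity still fluctuates from tree to tree, but it is much less
sensitive to a single rotation. The sensitivity is controlled by a Riccati
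equation, which produces the $\sqrt2$.

Some of the ideas come from other subjects. Measuring a set by its chance of
meeting a fractal percolation set is classical in potential theory, see
Lyons~\cite{Lyo} and Peres~\cite{Per}. Sums of squares of pivotal probabilities
are basic in the study of noise sensitivity~\cite{BKS}. Renewal sets whose
points are born and die one at a time are Spitzer's nearest particle systems,
which Griffeath and Liggett~\cite{GL} studied by test functions. The only
outside results used in our proofs are the textbook facts recalled in
Section~\ref{sec-back}.

\bigskip
We begin with the notations and an outline of the argument. We then construct
the slow function in an abstract setting, where the new exponent appears, and
apply it to the $m$-Tamari lattices. The last section deals with the other
usual graph on Fuss-Catalan objects, whose vertices are the dissections dual to
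$(m+1)$-ary trees.

\section{Background and notations}
\label{sec-back}

The integer $m\geq1$ is fixed. The letters $c$ and $C$ denote positive
constants that may change from line to line and never depend on the size of the
objects. We write $a\asymp b$ for $cb\leq a\leq Cb$.

\subsection{Paths and rotations}

An \emph{$m$-Dyck path} of size $n$ is a word with $n$ steps $U$ of height $m$
and $mn$ steps $D$ of height $-1$, all of whose prefixes have nonnegative
height. The number of such paths is
\begin{equation}
\label{cat}
\Cat_n=\frac1{mn+1}\binom{mn+n}{n}\asymp\rho^{-n}(n+1)^{-3/2},
\qquad \rho=\frac{m^m}{(m+1)^{m+1}}.
\end{equation}
In particular, for $n\geq1$,
\begin{equation}
\label{catlow}
\Cat_k\geq c\,\rho^{-k}n^{-3/2}\qquad(0\leq k\leq n).
\end{equation}

The \emph{arch} of a step $U$ is the shortest factor that starts with this step
and has total height $0$. Two arches of a path are either nested or disjoint.
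If $P$ is a path, then $UPD^m$ is an arch, so there are at least $\Cat_{k-1}$
arches of size $k$.

A \emph{rotation} replaces a factor $DE$ by $ED$, where $E$ is an arch. For
example, $UDDUDD$ rotates to $UDUDDD$ when $m=2$. The rotations are the cover
relations of the $m$-Tamari lattice~\cite{BPR,BFP}. We denote by $\Tam^{(m)}_n$
the undirected graph that they define on the paths of size $n$. For $m=1$, it
is the rotation graph of binary trees with $n$ nodes, and also the flip graph
of triangulations of a convex $(n+2)$-gon.

\subsection{Relaxation time}

Let $G$ be a finite graph and let $v$ be a uniformly random vertex. The
\emph{energy} of a real function $f$ on the vertices is
\begin{equation}
\label{energy}
\En(f)=\frac1{|G|}\sum_{\text{edges }\{v,v'\}}\bigl(f(v)-f(v')\bigr)^2
=\E\sum_{v'\sim v}\bigl(f(v)-f(v')\bigr)_+^2 ,
\end{equation}
where $|G|$ is the number of vertices and $a_+=\max(a,0)$. The second smallest
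eigenvalue of the Laplacian of $G$ is
\begin{equation}
\lambda(G)=\min_{f\text{ nonconstant}}\ \frac{\En(f)}{\Var f}.
\end{equation}

Let $d$ be the maximal degree. The \emph{random walk} on $G$ crosses each edge
at its current vertex with probability $1/(2d)$, and otherwise stays in place.
The uniform law is stationary, and the relaxation time is
$\trel=2d/\lambda(G)$. The total variation mixing time, at threshold $1/4$, is
at least $(\trel-1)\log2$, see~\cite[Chapter 12]{LP}. For $m=1$, this walk is
the lazy version of the walk considered by Aldous.

\subsection{Renewal sets}

Let $\beta$ be a probability law on the positive integers, and put
$\bar\beta(k)=\sum_{j\geq k}\beta(j)$. The \emph{renewal set} $\Omega_x$ is the
random subset of $\Z$ that contains $x$ and whose successive gaps, on both
sides of $x$, are independent with law $\beta$. We put
$u(k)=\P(x+k\in\Omega_x)$. Our laws will satisfy
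\begin{equation}
\label{half}
\bar\beta(k)\asymp k^{-1/2},\qquad u(k)\leq Ck^{-1/2}\qquad(k\geq1).
\end{equation}

They arise as follows. Let $S_k=\xi_1+\dots+\xi_k$, where the $\xi_i$ are
independent copies of an integer random variable with mean zero and finite
nonzero variance. It is classical~\cite[XII.7, XV.5, XVIII.5]{Fel} that
\begin{equation}
\label{walk}
\P(S_1\geq0,\dots,S_k\geq0)\asymp k^{-1/2},
\qquad
\sup_a\P(S_k=a)\leq Ck^{-1/2}.
\end{equation}
The first estimate remains true with $\geq$ replaced by $>$, $\leq$ or $<$.

An integer $k\geq1$ is a \emph{ladder time} if $S_k<S_j$ for all $0\leq j<k$.
The gaps between ladder times are independent and have the same law $\beta$ as
the first ladder time.

\begin{lemma}
\label{lem-ladder}
If $\xi_i\geq-m$, then $\beta$ satisfies~\eqref{half}, and
$\beta(k)\leq Ck^{-3/2}$.
\end{lemma}

\Proof
We have $\bar\beta(k)=\P(S_1,\dots,S_{k-1}\geq0)$. Reversing the order of the
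steps gives $u(k)=\P(S_1,\dots,S_k<0)$. So~\eqref{half} follows
from~\eqref{walk}.

Let $k\geq3$ and $l=\lfloor k/3\rfloor$. If the first ladder time is $k$, three
things happen. The first $l$ steps have nonnegative partial sums. The last $l$
steps, read backwards, have negative partial sums. Given those $2l$ steps, the
sum of the remaining ones takes one of $m$ prescribed values. Each condition
contributes a factor at most $Ck^{-1/2}$.
\qed

\subsection{Outline}

The proof of~\eqref{main} has three steps.
\begin{itemize}
\item Attach to each vertex $v$ a set of integers $\omega(v)$ that resembles a
renewal set satisfying~\eqref{half} and changes only locally along an edge.
\item Construct an independent random set $\R$, and show that the function
$f(v)=\P(\omega(v)\cap\R\neq\emptyset)$ has energy at most $Cn^{-1/\sqrt2}$.
\item Show that the variance of $f$ is bounded below.
\end{itemize}
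Only the first step depends on the graph, so we begin with the other two.

\section{The slow function}
\label{sec-slow}

\subsection{The hypotheses}

Fix a law $\beta$ satisfying~\eqref{half} and an integer $r\geq1$. Let $N$ be a
large integer and let $W=\{2N+1,\dots,3N\}$. For a nonempty subset
$J=\{x_1<\dots<x_k\}$ of $W$, put
\begin{equation}
\label{weight}
w(J)=\bar\beta(x_1-2N)\,\prod_{i=1}^{k-1}\beta(x_{i+1}-x_i)\ \bar\beta(3N+1-x_k).
\end{equation}
For every $x\in J$, this is the probability that $\Omega_x\cap W=J$. We say
that $x_i$ and $x_j$ are $|i-j|$ \emph{places apart} in $J$.

Let $G$ be a finite graph with a subset $\omega(v)\subset W$ attached to each
vertex $v$. We write $\omega$ for the set attached to a uniformly random
vertex. The elements of $\omega(v)\setminus\omega(v')$ are said to be
\emph{lost} along the edge from $v$ to $v'$. We assume the following.

\begin{itemize}
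\item[(H1)] Two points lost along the same edge from $v$ are at most $r$ places
apart in $\omega(v)$. Each point of $\omega(v)$ is lost along at most $r$ edges
from $v$.
\item[(H2)] For every nonempty $J\subset W$, we have
$\P(\omega=J)\leq CN^{-1/2}w(J)$.
\item[(H3)] We have $\P(x\in\omega)\geq cN^{-1/2}$ for every $x\in W$, and
$\P(\omega=\emptyset)\geq c$.
\end{itemize}

In this section, constants depend only on $\beta$, $r$ and the constants in
these hypotheses.

\subsection{The random set}

Let $B(z)=\sum_k\beta(k)z^k$. This function increases continuously from $0$ to
$1$ on $[0,1]$, so we can define $z(t)$ for $t\geq0$ by
\begin{equation}
\label{clock}
B(z(t))=1-e^{-t}.
\end{equation}
By~\eqref{half},
\[
1-B(z)=(1-z)\sum_{k\geq1}\bar\beta(k)z^{k-1}\asymp(1-z)^{1/2}.
\]
Let $T$ be the time at which $z(T)=1-1/N$. Then
\begin{equation}
\label{scale}
1-z(t)\asymp e^{-2t},\qquad e^T\asymp N^{1/2}.
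\end{equation}

Give each bond $\{i,i+1\}$ of $\Z$ an independent \emph{clock} $\tau_i$ with
$\P(\tau_i\leq t)=z(t)$. The bond is open from time $\tau_i$ on. The
\emph{blocks} at time $t$ are the connected components of $\Z$ for the open
bonds. They are finite intervals, and they merge as $t$ grows.

Each block is \emph{hit} at rate $1/2$, and a hit affects all its sites.
Formally, every finite interval carries an independent Poisson process of rate
$1/2$, whose points count as hits at the times when this interval is a block.

Let $\R$ be the set of sites that have not been hit by time $T$ and whose block
at time $T$ is contained in $W$. It is independent of the random vertex. Our
test function is
\begin{equation}
\label{test}
f(v)=\P\bigl(\omega(v)\cap\R\neq\emptyset\bigr),
\end{equation}
where the probability is over the clocks and the hits.

\begin{note}
\label{note-exp}
Let $\Omega_x$ be independent of the clocks. Two consecutive points of
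$\Omega_x$ at distance $k$ lie in the same block at time $t$ with probability
$z(t)^k$. Averaging over $k$ gives $B(z(t))=1-e^{-t}$. Different gaps use
different bonds. Hence the times at which consecutive points of $\Omega_x$
become connected are \emph{independent exponential variables of mean $1$}. This
is the purpose of~\eqref{clock}, and it makes the next computation independent
of $\beta$.
\end{note}

\subsection{A Riccati equation}
\label{sec-ric}

Let $\sigma_1,\sigma_2,\dots$ be independent exponential variables of mean $1$.
Consider the points $0,1,2,\dots$, and connect $i-1$ to $i$ from time
$\sigma_i$ on. Call the connected components \emph{classes}, and let each class
be hit independently at rate $1/2$.

Let $Z_t$ be the conditional probability, given the $\sigma_i$, that every
point in the class of $0$ at time $t$ has been hit by time $t$. Let
$t_1<t_2<\cdots$ be the times at which the class of $0$ grows, and let $K_j$ be
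the class that it absorbs at time $t_j$. Let $Y_j$ be the conditional
probability, given the $\sigma_i$, that every point of $K_j$ has been hit
before $t_j$.

The $t_j$ are the successive records of the sequence $(\sigma_i)$. After a
record with value $t$, the subsequent $\sigma_i$ form a fresh sequence. Those
preceding the first one larger than $t$ describe the absorbed class. The first
one larger than $t$ exceeds $t$ by an exponential variable independent of them.
It follows that
\begin{itemize}
\item the $t_j$ form a Poisson process of rate $1$;
\item given this process, the $Y_j$ are independent, and $Y_j$ has the law of
$Z_t$ at $t=t_j$.
\end{itemize}

\begin{lemma}
\label{lem-ric}
For all $t\geq0$, we have $\E Z_t^2\leq1-1/\sqrt2$.
\end{lemma}

\Proof
We have $Z_0=0$. Between two absorptions, one hit is enough to affect the whole
class, so $Z_t'=(1-Z_t)/2$. At time $t_j$, the value of $Z$ is multiplied by
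$Y_j$, because the two merging classes have been hit independently until then.
Thus $\psi(t)=\E Z_t$ and $\phi(t)=\E Z_t^2$ satisfy
\begin{equation}
\psi'=\tfrac12(1-\psi)+\psi(\psi-1),\qquad
\phi'=(\psi-\phi)+\phi(\phi-1),
\end{equation}
with $\psi(0)=\phi(0)=0$. The first equation reads
$\psi'=(1-\psi)(\frac12-\psi)$, so $\psi\leq\frac12$. The second one then gives
\begin{equation}
\phi'\leq(1-\phi)^2-\tfrac12 .
\end{equation}
The right-hand side vanishes at $1-1/\sqrt2$, so $\phi$ cannot exceed this
value.
\qed

\begin{lemma}
\label{lem-prod}
Let $s=\max(\sigma_1,\dots,\sigma_r)$ and $\Pi=\prod_{s<t_j\leq T}Y_j$. The
classes $K_j$ occurring in this product contain only points larger than $r$,
and
\begin{equation}
\E\,\Pi^2\leq4r\,e^{-T/\sqrt2}.
\end{equation}
\end{lemma}

\Proof
At time $s$, the class of $0$ already contains $0,\dots,r$, which proves the
first claim. Condition on $\sigma_1,\dots,\sigma_r$. By the argument given
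before Lemma~\ref{lem-ric}, the $t_j$ larger than $s$ form a Poisson process of
rate $1$ on $(s,\infty)$, and their marks $Y_j$ have the same description. If
$s\leq T$, the conditional expectation of $\Pi^2$ is therefore
\[
\exp\Bigl(-\int_s^T\bigl(1-\E Z_t^2\bigr)\,dt\Bigr)\leq e^{(s-T)/\sqrt2}.
\]
This upper bound also holds if $s>T$, since then $\Pi=1$. Finally,
$\E e^{s/\sqrt2}\leq r\,\E e^{\sigma_1/\sqrt2}=r/(1-1/\sqrt2)\leq4r$.
\qed

\subsection{The energy}

For $x\in J\subset W$, let $\Delta(J,x)$ be the probability that $x\in\R$ and
that every point of $J\cap\R$ is at most $r$ places from $x$ in $J$.

\begin{lemma}
\label{lem-piv}
For every $x\in W$,
\begin{equation}
\E\,\Delta(\Omega_x\cap W,x)^2\leq16r^2\,e^{-(1+\sqrt2)T}.
\end{equation}
\end{lemma}

\Proof
Take $\Omega_x$ independent of the clocks and the hits. The blocks partition
$\Omega_x$ into classes. Distinct classes lie in distinct blocks, so they are
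hit independently at rate $1/2$. By Note~\ref{note-exp}, the connection times
on the left and on the right of $x$ are two independent copies of the sequence
$(\sigma_i)$ of Section~\ref{sec-ric}. Let $\Pi_L$ and $\Pi_R$ be the
corresponding products from Lemma~\ref{lem-prod}.

Fix $\Omega_x$ and the clocks, and suppose that the event defining
$\Delta(\Omega_x\cap W,x)$ occurs. Then $x$ is not hit by time $T$, and its
block at time $T$ lies in $W$. Let $K$ be a class occurring in $\Pi_L$ or in
$\Pi_R$. Once absorbed, $K$ is in the block of $x$, and so receives no hit up
to time $T$. A point of $K$ not hit before the absorption would thus belong to
$\R$. This is excluded, since that point is more than $r$ places from $x$.
Hence every point of $K$ is hit before $K$ is absorbed.

The conditions on $x$ and on the various classes $K$ involve disjoint sets of
pairs (block, time), so they are independent. The first has probability
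$e^{-T/2}$. The conditional probability of our event is therefore at most
$e^{-T/2}\Pi_L\Pi_R$. Average over the clocks, square, apply Jensen's
inequality, and average over $\Omega_x$. We get
\[
\E\,\Delta(\Omega_x\cap W,x)^2\leq e^{-T}\,\E\,\Pi_L^2\ \E\,\Pi_R^2,
\]
and Lemma~\ref{lem-prod} concludes.
\qed

\begin{proposition}
\label{prop-en}
We have $\En(f)\leq CN^{-1/\sqrt2}$.
\end{proposition}

\Proof
Let $v'$ be a neighbour of $v$. The difference $f(v)-f(v')$ is at most the
probability that $\R$ meets $\omega(v)$ but not $\omega(v')$. On that event,
$\omega(v)\cap\R$ is a nonempty set of lost points. By (H1), there are at most
$r+1$ lost points and
\[
\bigl(f(v)-f(v')\bigr)_+\leq
\sum_{x\in\omega(v)\setminus\omega(v')}\Delta(\omega(v),x).
\]
The Cauchy-Schwarz inequality, the second part of (H1) and~\eqref{energy} give
\[
\En(f)\leq r(r+1)\,\E\sum_{x\in\omega}\Delta(\omega,x)^2 .
\]
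By (H2), Lemma~\ref{lem-piv} and~\eqref{scale},
\begin{align*}
\E\sum_{x\in\omega}\Delta(\omega,x)^2
&\leq CN^{-1/2}\sum_{x\in W}\ \sum_{J\ni x}w(J)\,\Delta(J,x)^2\\
&=CN^{-1/2}\sum_{x\in W}\E\,\Delta(\Omega_x\cap W,x)^2\\
&\leq CN^{1/2}\,N^{-(1+\sqrt2)/2}=CN^{-1/\sqrt2}.
\end{align*}
\qed

\subsection{The variance}

\begin{proposition}
\label{prop-var}
We have $\Var f\geq c$.
\end{proposition}

\Proof
The function $f$ vanishes when $\omega$ is empty, so that
$\Var f\geq\P(\omega=\emptyset)\,(\E f)^2$. By (H3), it is enough to bound
$\E f$ from below. Put $X=|\omega\cap\R|$. Then
\begin{equation}
\label{second}
\E f=\P(X>0)\geq\frac{(\E X)^2}{\E X^2}.
\end{equation}

Let $x$ lie in the middle third of $W$. On each side of $x$ there are at least
$N/4$ bonds inside $W$, and each is still closed at time $T$ with probability
$1/N$. So the block of $x$ at time $T$ lies in $W$ with probability at least
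$(1-e^{-1/4})^2$. Hence $\P(x\in\R)\geq ce^{-T/2}\geq cN^{-1/4}$, and (H3)
gives
\begin{equation}
\label{first}
\E X\geq cN^{1/4}.
\end{equation}

Now let $x,y\in W$ be at distance $k\geq1$, and let $\tau$ be the time at which
they become connected. By~\eqref{scale},
$\P(\tau\leq t)=z(t)^k\leq\exp(-cke^{-2t})$. Thus
\[
\E e^{-\tau/2}=\int_0^1\P(e^{-\tau/2}\geq a)\,da
\leq\int_0^1e^{-cka^4}da\leq Ck^{-1/4}.
\]
Given the clocks, the probability that neither $x$ nor $y$ is hit by time $T$
is $e^{-(T+\min(\tau,T))/2}$. Since $k\leq N$, we obtain
\[
\P(x,y\in\R)\leq e^{-T/2}\bigl(Ck^{-1/4}+e^{-T/2}\bigr)\leq CN^{-1/4}k^{-1/4}.
\]
By (H2) and~\eqref{half}, we also have
\[
\P(x,y\in\omega)\leq CN^{-1/2}u(k)\leq CN^{-1/2}k^{-1/2}.
\]
In the same way, $\P(x\in\omega\cap\R)\leq CN^{-3/4}$. Summing over $x$ and
$y$,
\[
\E X^2\leq CN\cdot N^{-3/4}\Bigl(1+\sum_{k=1}^Nk^{-3/4}\Bigr)\leq CN^{1/2}.
\]
Together with~\eqref{second} and~\eqref{first}, this gives $\E f\geq c$.
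\qed

\subsection{Conclusion}

Propositions~\ref{prop-en} and~\ref{prop-var} prove the following criterion.

\begin{theorem}
\label{th-crit}
If $G$ satisfies {\rm(H1)}, {\rm(H2)} and {\rm(H3)} for a law $\beta$
satisfying~\eqref{half}, then $\lambda(G)\leq CN^{-1/\sqrt2}$.
\end{theorem}

\section{The $m$-Tamari lattices}

We now verify the hypotheses for $\Tam^{(m)}_n$, with $n$ large. We first treat
(H2), in a form that will serve again in Section~\ref{sec-dual}.

\subsection{Ladder times of an excursion}

Let $(S_k)$ and $\beta$ be as in Lemma~\ref{lem-ladder}. An \emph{excursion} of
length $M$ is a walk with $S_k\geq0$ for $k\leq M$ and $S_M=0$. Put
$N=\lfloor M/6\rfloor$ and
\begin{equation}
\label{omega}
\omega=\{x\in W\ :\ S_x<S_j\ \text{ for all }N\leq j<x\}.
\end{equation}
These are the ladder times that fall in $W$, for the walk restarted at
time~$N$.

\begin{proposition}
\label{prop-exc}
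Suppose that the walk is an excursion of length $M$ with probability at least
$cM^{-3/2}$. Conditionally on this event, $\omega$ satisfies {\rm(H2)}.
\end{proposition}

\Proof
The set $\omega$ depends only on $\xi_{N+1},\dots,\xi_{3N}$. Fix these steps.
For the walk to be an excursion, the first $N$ steps must have nonnegative
partial sums, and the last $N$ steps, read backwards, must have nonpositive
partial sums. Moreover, given all the other steps, the sum
$\xi_{3N+1}+\dots+\xi_{4N}$ must take one prescribed value. These three groups
of steps are disjoint. By~\eqref{walk}, the conditional probability of an
excursion is at most $CN^{-3/2}$. So conditioning on an excursion multiplies
each probability $\P(\omega=J)$ by at most a constant, and it suffices to prove
(H2) for the unconditioned walk.

Let $J=\{x_1<\dots<x_k\}$. We decompose according to the last ladder time
$y\leq2N$, with $y=N$ if there is none:
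\[
\P(\omega=J)=\Bigl(\sum_{y=N}^{2N}u(y-N)\,\beta(x_1-y)\Bigr)
\prod_{i=1}^{k-1}\beta(x_{i+1}-x_i)\ \bar\beta(3N+1-x_k).
\]
In the sum, the terms with $y\geq3N/2$ contribute at most
$CN^{-1/2}\bar\beta(x_1-2N)$. By Lemma~\ref{lem-ladder}, the other terms
contribute at most $CN^{-3/2}\sum_{j=0}^Nu(j)\leq CN^{-1}$. This is also at
most $CN^{-1/2}\bar\beta(x_1-2N)$, because $x_1-2N\leq N$. Comparing
with~\eqref{weight} gives (H2).
\qed

\subsection{The ancestors of a step}

Number the steps $U$ of an $m$-Dyck path \emph{from right to left} as
$U_1,\dots,U_n$. Let $\xi_k+m$ be the length, possibly zero, of the run of
steps $D$ that follows $U_k$. Then $S_k$ is the height at which $U_k$ starts.
The $m$-Dyck paths thus correspond to the excursions of length $M=n$ with steps
at least $-m$.

Give the steps the law
\[
\P(\xi_k=j-m)=\frac1{m+1}\Bigl(\frac m{m+1}\Bigr)^j\qquad(j\geq0),
\]
which has mean zero. Each excursion then has probability $\rho^n$. So the
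conditioned law is uniform, and by~\eqref{cat} the event of being an excursion
has probability at least $cn^{-3/2}$. By Proposition~\ref{prop-exc}, the
set~\eqref{omega} satisfies (H2), with $N=\lfloor n/6\rfloor$.

For $x>N$, the arch of $U_x$ contains $U_N$ exactly when $U_{x-1},\dots,U_N$
all start strictly higher than $U_x$. Therefore
\begin{equation}
\label{anc}
\omega=\{x\in W\ :\ \text{the arch of $U_x$ contains $U_N$}\}.
\end{equation}

\subsection{The effect of a rotation}

Consider a rotation $P\,DE\,Q\to P\,ED\,Q$, where the displayed $D$ ends at
height $h$. It preserves the numbering of the steps $U$. The arches that start
in $E$ or in $Q$, and those that end in $P$, are unchanged.

Every other arch starts in $P$ at a height at most $h$, and these heights are
distinct. If the height is less than $h$, the arch ends in $Q$ and contains the
same steps $U$ before and after the rotation. If the height is $h$, the arch
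ends at the displayed $D$, and the rotation adds to it the steps of $E$.

By~\eqref{anc}, a rotation therefore loses no point of $\omega$, and an inverse
rotation loses at most one. An inverse rotation that loses $x$ must move the
last step $D$ of the arch of $U_x$ across an arch ending just before that step.
At most one arch ends at a given position, so there is at most one such inverse
rotation. Hence (H1) holds with $r=1$.

\subsection{Two counts}

Both parts of (H3) are proved by inserting arches into a smaller path. We
always insert just before $U_i$, or at the end of the path when $i=0$, so that
exactly $i$ steps $U$ lie to the right of the inserted factor.

Let $x\in W$ and $0\leq i<N$. Insert an arch of size $x-i$ into a path of size
$n-x+i$. The inserted steps $U$ are $U_x,\dots,U_{i+1}$, so $x\in\omega$. The
resulting path determines $i$ and both pieces, since the inserted factor is the
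arch of $U_x$. By~\eqref{cat} and~\eqref{catlow},
\[
\P(x\in\omega)\geq\frac1{\Cat_n}\sum_{i=0}^{N-1}\Cat_{x-i-1}\Cat_{n-x+i}
\geq cN\,\frac{n^{-3}}{n^{-3/2}}\geq cN^{-1/2}.
\]

Now let $0\leq i<N\leq j\leq2N$ and $3N<k\leq4N$. Insert the concatenation of
two arches, of sizes $k-j$ and $j-i$, into a path of size $n-k+i$. The first
arch contains all the $U_x$ with $x\in W$, hence all their arches, and it does
not contain $U_N$. So $\omega$ is empty.

An arch that strictly contains one of the two inserted arches starts at a lower
height, and so contains both. Hence the first inserted arch is the largest one
containing $U_{3N}$ but not $U_N$, and the second is the largest one containing
$U_N$ but not $U_{3N}$. All the choices can thus be recovered from the
resulting path. There are at least $N^3$ triples $(i,j,k)$, so that
\[
\P(\omega=\emptyset)\geq cN^3\,\frac{n^{-9/2}}{n^{-3/2}}\geq c .
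\]

\subsection{Conclusion}

Theorem~\ref{th-crit} now applies. The path $(UD^m)^n$ admits $n-1$ rotations,
so the maximal degree is at least $n-1$. After adjusting the constants for
small $n$, we obtain our main result.

\begin{theorem}
\label{th-tam}
For every $m\geq1$, there are positive constants $c_m$ and $C_m$ such that, for
all $n\geq2$,
\begin{equation}
\lambda\bigl(\Tam^{(m)}_n\bigr)\leq C_m\,n^{-1/\sqrt2}.
\end{equation}
The relaxation time and the mixing time of the random walk on $\Tam^{(m)}_n$
are at least $c_m\,n^{1+1/\sqrt2}$. In particular, the relaxation time of the
flip walk on triangulations of a convex $(n+2)$-gon is not $O(n^{3/2})$, and
the conjecture of Aldous is false.
\end{theorem}

\begin{note}
No bottleneck accounts for this slowness. For $m=1$, Eppstein and
Frishberg~\cite{EF} showed that the edge expansion is at least
$c/(\sqrt n\log n)$. Indicator functions of sets of trees therefore cannot
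improve the bound $n^{3/2}$ by more than a logarithm.
\end{note}

\section{The duals of the $(m+1)$-ary trees}
\label{sec-dual}

The $(m+1)$-ary trees with $n$ nodes are dual to the dissections of a convex
$(mn+2)$-gon into $(m+2)$-gons. A \emph{flip} removes a diagonal, and replaces
it by one of the $m$ other diagonals that halve the resulting $(2m+2)$-gon. Let
$\Dis^{(m)}_n$ be the graph of flips, which is regular of degree $m(n-1)$. It
coincides with $\Tam^{(m)}_n$ when $m=1$.

On trees, a flip involves a node and one of its children that is also a node.
These two nodes carry $2m+1$ subtrees $A_0,\dots,A_{2m}$, of which $m+1$
consecutive ones are grouped under the child. The flip changes which $m+1$
consecutive subtrees are grouped.

\subsection{The subtrees to the right of a leaf}

Put $M=mn$ and $N=\lfloor M/6\rfloor$, with $n$ large. Number the leaves
$1,\dots,M+1$ from left to right. Read the tree in preorder, writing $U$ for a
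node and $D$ for a leaf, and drop the last leaf. This gives a bijection with
the $m$-Dyck paths of size $n$.

If the $k$-th $D$ is immediately preceded by a run of exactly $j$ steps $U$,
put $\xi_k=mj-1$. The trees then correspond to the excursions of length $M$
with such steps. Give the steps the law
\[
\P(\xi_k=mj-1)=\frac m{m+1}\Bigl(\frac1{m+1}\Bigr)^j\qquad(j\geq0).
\]
It has mean zero, and each excursion again has probability $\rho^n$. By
Proposition~\ref{prop-exc}, the set~\eqref{omega} satisfies (H2).

Call \emph{bushes} the maximal subtrees all of whose leaves are larger than
$N$. A bush may be a single leaf. After leaf $N$, the preorder reading goes
through the bushes one after the other. Each bush ends at the first time the
height falls below its starting value. So $\omega$ is the set of last leaves of
bushes that belong to $W$.

\subsection{The effect of a flip}

If leaf $N$ lies in none of the $A_l$, the flip does not change the leaf set of
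any bush. Suppose that it lies in $A_j$. Then only the bushes covering
$A_{j+1},\dots,A_{2m}$ can change. Each of them is a union of consecutive
$A_l$, both before and after the flip. So the lost points are among the last
leaves of $A_{j+1},\dots,A_{2m-1}$, and they are at most $2m$ places apart.

If $x$ is lost, the lowest common ancestor of the leaves $x$ and $x+1$ is one
of the two nodes involved in the flip. A given node is involved in at most
$m(m+2)$ flips. Hence (H1) holds with $r=m(m+2)$.

\subsection{Two counts}

Let $x\in W$, and choose $1\leq i\leq N$ with $i\equiv x\pmod m$. In a smaller
tree, replace leaf $i$ by a node whose first subtree has leaves $i,\dots,x$ and
whose other subtrees are single leaves. The first subtree contains leaf $N$ and
ends at $x$, so $x\in\omega$. It is the largest subtree ending at $x$, so the
choices can be recovered from the result. There are at least $cN$ choices of
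$i$, and two free trees with $n-1$ nodes in total. As before,
\eqref{catlow} gives $\P(x\in\omega)\geq cN^{-1/2}$.

Now choose $1\leq i\leq N\leq j\leq2N$ and $3N<k\leq4N$, with
$j-i\equiv k-j-1\equiv0\pmod m$. Replace leaf $i$ of a smaller tree by a node
whose first two subtrees have leaves $i,\dots,j$ and $j+1,\dots,k$, the others
being single leaves. The second subtree is a bush that contains $W$ and ends
after it, so $\omega$ is empty. The inserted node is the lowest common ancestor
of the leaves $N$ and $3N$, so the choices can again be recovered. There are at
least $cN^3$ triples, and three free trees with $n-1$ nodes in total. Hence
$\P(\omega=\emptyset)\geq c$.

\subsection{Conclusion}

The three hypotheses hold, and Theorem~\ref{th-crit} gives the following.

\begin{theorem}
For every $m\geq1$ and $n\geq2$, we have
$\lambda(\Dis^{(m)}_n)\leq C_m\,n^{-1/\sqrt2}$. The relaxation time and the
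mixing time of the flip walk on dissections of a convex $(mn+2)$-gon into
$(m+2)$-gons are at least $c_m\,n^{1+1/\sqrt2}$.
\end{theorem}

We do not claim that this exponent is sharp. The test function only sees the
sizes of the subtrees on one side of a branch, and the use of Jensen's
inequality in Lemma~\ref{lem-piv} discards the averaging over the clocks. For
$m=1$, Theorem~\ref{th-tam} and the bound announced in~\cite{AFST} leave the
range from $1+1/\sqrt2$ to $2$.

\end{document}
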